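# Cutoff profiles of the weakly asymmetric simple exclusion process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the cutoff window and the total variation limit profile of the simple exclusion process on a segment of $N$ sites, at positive density, for every bias $\epsilon$ with $N^{-1}\log N\ll\epsilon\ll1$. For $\epsilon\ll N^{-1/3}$ the profile is the distance between two Poisson point processes, except at half filling, where it is Gaussian. For $\epsilon\asymp N^{-1/3}$ it is a functional of the narrow wedge solution of the KPZ equation. For $\epsilon\gg N^{-1/3}$ it is the GUE Tracy–Widom law. The proof combines two Markov dualities with a self-averaging estimate.

**Contents.** 1. Introduction. 2. The ASEP on $\mathbb Z$. 3. Markov duality. 4. Microscopic Hopf–Cole transform. 5. Likelihood ratios and proof of Theorem 1.2 (i), (ii). 6. Proof of Theorem 1.2 (iii). 7. Proof of Proposition 4.3 via self-averaging. Appendix A. One point distribution.

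## 1. Introduction

### 1.1. Cutoff profiles and weak asymmetry

A sequence of Markov chains has *cutoff* if its distance to equilibrium falls from $1$ to $0$ within a *window* much shorter than the mixing time. The limit of the distance inside that window is the *profile*.

For symmetric exclusion, Lacoin proved cutoff on the segment [Lac16a] and found a Gaussian profile on the circle [Lac16b]; see [Che26] for tori. For the asymmetric simple exclusion process (ASEP) with a fixed bias, the order of the mixing time was found in [BBHM05] and cutoff was proved in [LL19]. Bufetov and Nejjar [BN22] then showed that the window is $N^{1/3}$ and that the profile is the GUE Tracy–Widom law. Their result has been extended to card shuffling [Zha22], to one open boundary [HS23] and to other initial data [HN25], each time at fixed bias.

For a vanishing bias $\epsilon$, Levin and Peres [LP16] found the order of the mixing time. Labbé and Lacoin [LL20] proved cutoff at the hydrodynamic time in their *large bias regime* $\epsilon N\gg\log N$, and at a different time when $\epsilon N\ll\log N$. As far as we know, neither the window nor the profile has been found for any vanishing bias. We find both throughout the large bias regime, at every positive density.

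The problem differs in kind from the one with fixed bias. There the equilibrium stays within $O(1)$ moves of one configuration, and mixing reduces to a hitting time. Here the equilibrium has a random interface of width $1/\epsilon$, and we must compare two laws on this growing region.

### 1.2. The ASEP on a segment

Place $k$ particles and $m=N-k$ holes on the sites $\{-m+1,\dots,k\}$. A particle jumps to the right at rate $1$ and to the left at rate $q=e^{-\epsilon}$, provided that the target is an empty site of the segment. Let $P_t$ be the transition kernel and $\mu_N$ the stationary law. We study the worst case total variation distance
$$d_N(t)=\max_\xi\|P_t(\xi,\cdot)-\mu_N\|.$$
By particle–hole symmetry we may take $k\le m$. The following condition is in force throughout.

**Condition 1.1.** As $N\to\infty$, we have $k/N\to\alpha\in(0,\frac12]$, $\epsilon\to0$ and $\epsilon N/\log N\to\infty$.

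### 1.3. Result

Put $\lambda=1/q$, $a=m-k$, $\ell=\lfloor\epsilon^{-1}\log\epsilon^{-1}\rfloor$ and
$$\rho=\frac{\sqrt\alpha}{\sqrt\alpha+\sqrt{1-\alpha}},\qquad\chi=\rho(1-\rho),\qquad\tau_0=(\sqrt k+\sqrt m)^2,\qquad T_N=\chi^2\epsilon^3\tau_0.$$
We measure time by $\tau=(1-q)t$. In this unit, [LL20] gives the mixing time $(1+o(1))\tau_0$. To centre the window, define
$$n(\tau,x)=\frac{(\tau-a-x)^2}{4\tau},\qquad V(\tau)=\Big(\epsilon^2\sum_{|x|\le\ell}q^x\lambda^{2(k-n(\tau,x))}\Big)^{1/2}.$$
The function $V$ is strictly decreasing for $\tau>a+\ell$. Since $n(\tau_0,0)=k$, we have $\log V(\tau_0)=O(\log N)$. Moreover,
$$(\log V)'(\tau)=-(\chi+o(1))\epsilon\qquad\text{when }\tau/\tau_0\to1.\tag{1.1}$$
So for large $N$ there is a unique $\tau_N>a+\ell$ with $V(\tau_N)=\sqrt{4\pi T_N}$, and $\tau_N=\tau_0+O(\epsilon^{-1}\log N)$.

For a random variable $X\ge0$, define a number $\mathsf d(X)$ as follows.

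- If $\alpha<\frac12$, put $\beta=\sqrt{1-2\rho}$. Then $\mathsf d(X)$ is the total variation distance between the Poisson process on $\mathbb R$ of intensity $e^y\,dy$ and the Cox process of random intensity $(e^y+\beta\rho Xe^{\rho y})\,dy$.
- If $\alpha=\frac12$, then $\mathsf d(X)$ is the total variation distance between $\mathcal N$ and $\mathcal N+X/2$, where $\mathcal N$ is a standard Gaussian independent of $X$.

Let $\mathcal Z$ solve the stochastic heat equation $\partial_t\mathcal Z=\frac12\partial_x^2\mathcal Z+\mathcal Z\dot{\mathcal W}$ with $\mathcal Z(0,\cdot)=\delta_0$, where $\dot{\mathcal W}$ is space-time white noise. Thus $\log\mathcal Z$ is the narrow wedge solution of the KPZ equation. Put
$$W_T=\sqrt{4\pi T}\,e^{T/12}\mathcal Z(2T,0)\quad(T>0),\qquad W_0=1.$$

**Theorem 1.2.** *Assume Condition 1.1 and fix $z\in\mathbb R$.*

*(i) If $T_N\to0$, then*
$$d_N\Big(\frac{\tau_N+z/(\chi\epsilon)}{1-q}\Big)\longrightarrow\mathsf d(e^{-z}).$$

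*(ii) If $T_N\to T\in(0,\infty)$, then*
$$d_N\Big(\frac{\tau_N+z/(\chi\epsilon)}{1-q}\Big)\longrightarrow\mathsf d(e^{-z}W_T).$$

*(iii) If $T_N\to\infty$, then*
$$d_N\Big(\frac{\tau_N+z(\tau_0/\chi)^{1/3}}{1-q}\Big)\longrightarrow1-F_{\rm GUE}(z).$$

**Remark 1.3.** The limits in (i) and (ii) lie in $(0,1)$. They tend to $1$ as $z\to-\infty$ and to $0$ as $z\to\infty$. This uses $W_T>0$ [Mue91] and, for $\alpha<\frac12$, the fact that the Hellinger integral $\int(\sqrt{e^y+ce^{\rho y}}-e^{y/2})^2dy$ is finite and vanishes as $c\to0$. Hence the window in the original time has order $\max(\epsilon^{-2},\epsilon^{-1}N^{1/3})$.

**Remark 1.4.** If $\epsilon N\gg\log^2N$, a Taylor expansion makes the centring explicit. Let $\rho_N,\chi_N$ be defined with $k/N$ in place of $\alpha$. Then
$$\tau_N=\tau_0+\frac1{2\chi_N\epsilon}\log\frac{V(\tau_0)^2}{4\pi T_N}+o(1/\epsilon).$$
Here $V(\tau_0)^2\sim\epsilon^{2\rho_N}/(1-2\rho)$ if $\alpha<\frac12$, and $V(\tau_0)^2\sim2\epsilon\log\epsilon^{-1}$ if $k=N/2$.

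We do not treat $\alpha=0$ or $\epsilon N=O(\log N)$.

### 1.4. Method

Our starting point is the idea by which Lin [Lin19], building on [CGST20], derived the KPZ equation from the higher spin six vertex model. That model has two dualities. The first involves only the exponential of the height function, while the second also involves occupation variables. Those variables are discrete gradients of the exponential, and they *self-average* because the gradients can be moved onto the dual transition kernel. Lin uses this to identify a quadratic variation. We use it to identify a likelihood ratio.

We first construct a kernel $\Phi$ that commutes with the ASEP on $\mathbb Z$. It turns a step-like configuration $\zeta$ into one with holes far to the left and particles far to the right. The first duality shows that, near the mixing time, the process on the segment is close in total variation to $\Phi$ applied to an ASEP on $\mathbb Z$.

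The second duality expresses the density of $\Phi(\zeta,\cdot)$ with respect to equilibrium, up to a small error, as an explicit product. This product depends on the Hopf–Cole transform $Z$ of $\zeta$ and on the individual variables $\zeta(x)$. When $T_N$ is bounded we prove two facts.

**(A)** Across the interface, $Z$ is close to a single random amplitude.

**(B)** In weighted sums, $\zeta(x)$ may be replaced by $\rho$, uniformly in the weights.

The uniformity in (B) lets us take the weights from independent copies of $\zeta$. In this way a two-particle estimate controls the whole product. When $T_N\to\infty$ the amplitude is either tiny or huge, and cruder estimates suffice.

The Hopf–Cole transform of the ASEP is due to Gärtner [Gär88], and the gradient estimate behind (B) has its roots in [BG97]. The second duality is that of Schütz [Sch97]. Running a stationary exclusion process on the labels of the particles is a known device; see [BS09, ABJ23]. The kernel $\Phi$ applies it twice, and plays a role similar to that of the Mallows elements in [BN22].

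### 1.5. Outline

Section 2 describes the blocking measure and Section 3 the dualities. Section 4 passes from the segment to $\mathbb Z$ and states two propositions on the Hopf–Cole transform. Sections 5 and 6 deduce Theorem 1.2 from them. They are proved in Section 7 and Appendix A.

### 1.6. Notation

The constants $C,c>0$ do not depend on $N$ or on the initial condition. We write $\Rightarrow$ for convergence in law and $\nabla f(x)=f(x)-f(x-1)$. The law with density $f$ with respect to $\mu$ is written $f\mu$. The symbols $O_P$ and $o_P$ refer to bounds in probability.

## 2. The ASEP on $\mathbb Z$

A *height function* is a map $H:\mathbb Z\to\mathbb Z$ whose increments $\eta=\nabla H$ lie in $\{0,1\}$ and are constant near each of $\pm\infty$. We put $G(x)=H(x)-x$. The ASEP replaces $H(x)$ by $\max(H(x-1),H(x+1)-1)$ at rate $1$, and by $\min(H(x-1)+1,H(x+1))$ at rate $q$. Using the same clocks for several initial conditions is the *basic coupling*. It preserves the pointwise order of height functions.

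Let $\Omega$ be the set of $H$ with $H(x)=0$ for $x\ll0$ and $H(x)=x$ for $x\gg0$. For such $H$, the value $H(x)$ counts the particles in $(-\infty,x]$ and $G(x)$ counts the holes in $(x,\infty)$. The *blocking measure* on $\Omega$ is
$$\mu(H)\propto q^{\sum_x\eta(x)G(x)}.$$
It is reversible for the update at each single site.

We identify configurations on the segment with those $H\in\Omega$ for which $H(-m)=0$ and $H(k)=k$. The segment dynamics suppresses the updates outside $(-m,k)$, and $\mu_N$ is $\mu$ conditioned on this set. Define
$$D(x)=\eta(x)\lambda^{G(x)}=\eta(x)\lambda^{G(x-1)}.$$

**Lemma 2.1.** *Let $H$ have law $\mu$.*

*(a) Given $(\eta(y))_{y<x}$, the probability that $\eta(x)=1$ is $q^{G(x-1)}$. Hence the variables $D(x)-1$ are martingale differences with conditional variances $\lambda^{G(x-1)}-1$.*

*(b) We have $\mathbb E\lambda^{H(x)}=1+\lambda^x$, $\operatorname{Var}D(x)=q^{x-1}$ and $\operatorname{Cov}(\lambda^{H(x)},\lambda^{H(y)})=(\lambda-1)\lambda^{x\wedge y}$.*

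*(c) The law of $(\eta(x))_{x\le j}$ is within total variation distance $\lambda^j$ of the product Bernoulli law with means $\lambda^{x-1}/(1+\lambda^{x-1})$.*

*Proof.* (a) Given the past, $[x,\infty)$ contains $g=G(x-1)$ holes. Shift a configuration on $[x,\infty)$ one step to the right and put a particle at $x$. This is a bijection onto the configurations with $g$ holes and $\eta(x)=1$, and it multiplies the weight by $q^g$.

(b) Telescoping gives
$$\lambda^{H(x)}=1+(\lambda-1)\sum_{y\le x}\lambda^{y-1}D(y).$$
Since $\mathbb ED(y)=1$, this gives the mean. Then $\operatorname{Var}D(x)=\mathbb E\lambda^{G(x-1)}-1=q^{x-1}$, and the covariance follows by orthogonality.

(c) The relative entropy of ${\rm Ber}(p)$ with respect to ${\rm Ber}(p')$ is at most $(p-p')^2/(p'(1-p'))$. For $p=\lambda^{x-1-H(x-1)}$ and $p'=\lambda^{x-1}/(1+\lambda^{x-1})$, this is at most
$$\lambda^{x-1}\big(\lambda^{H(x-1)}-1-\lambda^{x-1}\big)^2.$$
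By (b) and the chain rule, the total relative entropy is at most $(\lambda-1)\sum_{x\le j}\lambda^{2x-2}\le\lambda^{2j}$. Apply Pinsker's inequality. ∎

## 3. Markov duality

### 3.1. The first duality

Let $R$ be the random walk with generator
$$\mathcal Lf(x)=f(x-1)+qf(x+1)-(1+q)f(x).$$
Checking the four values of $(\eta(x),\eta(x+1))$ shows that the ASEP generator sends $\lambda^{H(x)}$ to $(\mathcal L\lambda^H)(x)$. Hence
$$\mathbb E\lambda^{H_t(x)}=\mathbf E_x\lambda^{H_0(R_t)}.\tag{3.1}$$
On the segment the same holds with $R$ stopped on $\{-m,k\}$.

For $r\in(0,1)$, let $\mathbf P^r$ be the law of the walk with left rate $q^r$ and right rate $q^{1-r}$. Put $\gamma_r=(1-q^r)(1-q^{1-r})$. For a functional $F$ of the path up to time $t$,
$$\mathbf E_x[F]=\lambda^{rx}e^{-\gamma_rt}\,\mathbf E_x^r[F\lambda^{-rR_t}].\tag{3.2}$$
With $\tau=(1-q)t$, Taylor expansion gives
$$\gamma_rt=\epsilon\tau r(1-r)-\tfrac1{12}\epsilon^3\tau r^2(1-r)^2+O(\epsilon^5\tau),\qquad\mathbf E^r_xR_t=x-(1-2r)\tau+O(\epsilon^2\tau).\tag{3.3}$$

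### 3.2. The second duality

Call a height function $h$ *step-like* if $\zeta=\nabla h$ equals $1$ near $-\infty$ and $0$ near $+\infty$. We write $u=\lambda^h$. Take independent height functions $\sigma,\sigma'$ with law $\mu$, and set
$$H'(x)=\sigma(h(x)),\qquad H(x)=H'(x)+\sigma'(x-H'(x)).\tag{3.4}$$
Let $\Phi(h,\cdot)$ be the law of $H\in\Omega$.

In words, a particle of $h$ at $x$ has label $h(x)$, and it is kept if $\sigma$ has a particle at that label. A hole of $H'$ at $x$ has label $x-H'(x)$, and it is filled if $\sigma'$ has a particle at that label. Since $\sigma(j),\sigma'(j)\ge\max(j,0)$, we have $H\ge h$.

**Proposition 3.1.** *Let $h_t$ be the ASEP started from a step-like $h$. Then $\mathbb E\Phi(h_t,\cdot)$ is the law at time $t$ of the ASEP with initial law $\Phi(h,\cdot)$. Moreover, under $\Phi(h,\cdot)$ and for $x\le y$,*
$$\mathbb E\lambda^{H(x)}=1+\lambda^x+u(x),\qquad\operatorname{Cov}(\lambda^{H(x)},\lambda^{H(y)})=(\lambda-1)\big(\lambda^x+\lambda^xu(y)+u(x)\big).\tag{3.5}$$

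*Proof.* Given the path of $h_t$, let $\sigma_t$ evolve as an ASEP in which the update at $j$ is allowed only while the particles labelled $j$ and $j+1$ are neighbours. Each update is reversible for $\mu$, so $\sigma_t$ has law $\mu$ conditionally on that path.

The process $H'_t=\sigma_t\circ h_t$ is an ASEP. Indeed, across an edge holding one particle of $h_t$, that particle carries its mark with the ASEP rates. Across an edge holding two particles, the marks are exchanged with the ASEP rates.

Likewise, let $\sigma'_t$ be updated at $j$ only while the holes of $H'_t$ labelled $j$ and $j+1$ are neighbours. The same argument shows that (3.4) defines an ASEP $H_t$. It also shows that $\sigma_t,\sigma'_t$ have law $\mu$ and are independent of each other and of $h_t$. This proves the first claim.

By Lemma 2.1(b), given $H'$, the mean in (3.5) is $\lambda^{H'(x)}+\lambda^x$ and the covariance is $(\lambda-1)\lambda^{x+H'(y)}$. Applying the same lemma to $\sigma$ gives (3.5). ∎

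Suppose that the set of kept particles is a finite set $B$. Deleting the sites of $B$ maps $\{H\in\Omega:\eta=1\text{ on }B\}$ bijectively onto $\Omega$. It sends $H$ to $\sigma'$ and multiplies the $\mu$-weight by $\prod_{x\in B}\lambda^{G(x)}$. Therefore, given $B$, the law of $H$ is $\big(\prod_{x\in B}D(x)\big)\mu$. This product is Schütz's duality functional.

If $B$ contains each site $x$ independently with probability $w(x)$, where $w$ has finite support, the resulting density is
$$L_w=\prod_x\big(1+w(x)(D(x)-1)\big).\tag{3.6}$$

**Lemma 3.2.** *Let $h$ be step-like and let $x_-\le x_1\le x_+$ be integers. Put*
$$w(x)=\mathbf 1_{\{x_-<x\le x_1\}}\,\zeta(x)\frac{u(x-1)}{1+u(x-1)}.$$
*Then*
$$\|\Phi(h,\cdot)-L_w\mu\|\le\frac{u(x_-)}\epsilon+u(x_+)+\frac{q^{x_+}(1+u(x_+))}\epsilon+\Big(\sum_{x_1\le x<x_+}q^xu(x)^2\Big)^{1/2}.$$

*Proof.* Let $w^+$ be the weight obtained for $x_1=x_+$. By Lemma 2.1(c) with $j=h(x_+)$, at a cost $u(x_+)$ we may assume that the particles at sites $x\le x_+$ are kept independently, with probabilities $u(x-1)/(1+u(x-1))$. The chance that one of them is kept in $(-\infty,x_-]$ is at most $\sum_{j\le h(x_-)}\lambda^{j-1}\le u(x_-)/\epsilon$.

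Using the same $\sigma'$, we obtain a coupling of $\Phi(h,\cdot)$ and $L_{w^+}\mu$ that agrees on $(-\infty,x_+]$ outside these two events. The two height functions then agree everywhere if $G(x_+)=0$. By (3.5), the chance that $G(x_+)\ge1$ is at most
$$\epsilon^{-1}\,\mathbb E[\lambda^{G(x_+)}-1]=\epsilon^{-1}q^{x_+}(1+u(x_+)).$$

It remains to compare $L_{w^+}\mu$ with $L_w\mu$. Under $L_{w^+}\mu$, the conditional probability of a particle at $x$ is $p+w^+(x)(1-p)$, where $p=q^{G(x-1)}$. As in Lemma 2.1(c), its relative entropy with respect to $L_w\mu$ is at most
$$\sum_{x_1<x\le x_+}w^+(x)^2\,\mathbb E[\lambda^{G(x-1)}-1],$$
with the expectation taken under $L_{w^+}\mu$. Conditioning on $B$ gives
$$\mathbb E[\lambda^{G(x)}-1]=q^x\prod_{y\le x}\big(1+(\lambda-1)w^+(y)\big)\le q^x\prod_{y\le x}\frac{1+u(y)}{1+u(y-1)}=q^x(1+u(x)).$$
So the entropy is at most $\sum_{x_1\le x<x_+}q^xu(x)^2$. Pinsker's inequality completes the proof. ∎

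## 4. Microscopic Hopf–Cole transform

From now on $t=\tau/(1-q)$ with $\tau/\tau_0\to1$.

Extend a configuration $\xi$ on the segment by particles on the left and holes on the right. Let $h^\xi_t$ be the ASEP on $\mathbb Z$ started from this step-like configuration, with $h^\xi_0(k)=k$. Write $u_t=\lambda^{h^\xi_t}$. A superscript $*$ refers to the configuration with all particles packed to the left. Thus $h^*_0(x)=k+\min(x+a,0)$ is step initial data, and $h^\xi_t\le h^*_t$ in the basic coupling.

### 4.1. From the segment to the line

**Proposition 4.1.** *We have $\|\mu_N-\mu\|\to0$ and $\max_\xi\|P_t(\xi,\cdot)-\mathbb E\Phi(h^\xi_t,\cdot)\|\to0$.*

*Proof.* By Lemma 2.1(b), the event that defines $\mu_N$ fails with probability at most $(q^m+q^k)/\epsilon\to0$.

Let $H_t$ be the process on the segment. Let $\tilde H_t$ be the ASEP on $\mathbb Z$ with initial law $\Phi(h^\xi_0,\cdot)$, run with the same clocks. Outside $(-m,k)$, $H_t$ equals the minimal element $\max(x,0)$ of $\Omega$. Since $\tilde H_0\ge H_0$, it follows that $\tilde H_t\ge H_t$. By Proposition 3.1, $\tilde H_t$ has law $\mathbb E\Phi(h^\xi_t,\cdot)$. We show that $\tilde H_t=H_t$ with high probability.

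We have $u_0(y)\lambda^{-\rho y}\le\lambda^{k+\rho a}$ and $k+\rho a=(1-\rho)k+\rho m=\chi\tau_0+o(N)$. By (3.2) and (3.3), for every event $\mathcal A$ of the path,
$$\mathbf E_x[u_0(R_t);\mathcal A]\le\lambda^{\rho x}e^{o(\epsilon N)}\,\mathbf P^\rho_x(\mathcal A).\tag{4.1}$$
Let $M=\lfloor\delta N\rfloor$, where $\delta<\alpha/2$ is a small constant. By (3.1), (3.5) and (4.1), both $\mathbb E\lambda^{\tilde H_t(-M)}-1$ and $\mathbb E\lambda^{\tilde H_t(M)-M}-1$ are at most $e^{-c\delta\epsilon N}=o(\epsilon)$. Hence, with high probability, both processes equal $\max(x,0)$ on $|x|\ge M$.

Now let $|x|\le M$, and let $\theta$ be the hitting time of $\{-m,k\}$. Then
$$\mathbb E[\lambda^{\tilde H_t(x)}-\lambda^{H_t(x)}]=1+\lambda^x+\mathbf E_xu_0(R_t)-\mathbf E_xu_0(R_{t\wedge\theta}).$$
The process $\lambda^{R}$ is a martingale, $u_0(-m)=1$ and $u_0(k)=\lambda^k$. So the right side is at most
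$$\mathbf E_x[1+\lambda^{R_t};\theta>t]+q^m+\lambda^{x-k}+\mathbf E_x[u_0(R_t);\theta\le t].\tag{4.2}$$

On $[-m,k]$ we have
$$(1+\lambda^y)\lambda^{-\rho y}\le\lambda^{\rho m}+\lambda^{(1-\rho)k}\le\lambda^{k+\rho a}e^{-c\epsilon N}.$$
By (3.2), the first term of (4.2) is therefore at most $\lambda^{\rho x}e^{-c\epsilon N}$.

Under $\mathbf P_x^\rho$, the mean of the walk moves linearly from $x$ to $x-a+o(N)$. It stays at distance at least $\alpha N/3$ from $\{-m,k\}$. The exponential Doob inequality gives $\mathbf P^\rho_x(\theta\le t)\le2e^{-cN^2/t}\le e^{-c\epsilon N}$. By (4.1), the last term of (4.2) obeys the same bound as the first.

These constants do not depend on $\delta$. For small $\delta$ we conclude that $\mathbb P(\tilde H_t(x)\ne H_t(x))\le\epsilon^{-1}e^{-c\epsilon N}$. The sum over $|x|\le M$ tends to zero by Condition 1.1. ∎

### 4.2. The normalized transform

Define
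$$Y(x)=\epsilon^{-1}\lambda^{h^\xi_t(x)-k+n(\tau,x)},\qquad\varphi(x)=\frac{\epsilon\lambda^{k-n(\tau,x)}}{V(\tau)},\qquad Z(x)=\frac{u_t(x)}{\varphi(x)}=V(\tau)Y(x).$$
Put $\omega(x)=q^x\varphi(x)^2$. Since $\ell=o(N)$, uniformly in $|x|\le2\ell$ we have
$$\frac{\varphi(x+1)}{\varphi(x)}=e^{(\rho+o(1))\epsilon},\qquad\frac{\omega(x+1)}{\omega(x)}=e^{-(1-2\rho+o(1))\epsilon},\qquad\text{and}\quad\sum_{|x|\le\ell}\omega(x)=1.\tag{4.3}$$
It follows that
$$\omega(-\ell)\sim\beta^2\epsilon\ \text{ if }\rho<\tfrac12,\qquad\max_{|x|\le\ell}\omega(x)=o(\epsilon)\ \text{ if }\rho=\tfrac12.\tag{4.4}$$
Also $\varphi(x)\max(1,q^x)=(\omega(x)\lambda^{|x|})^{1/2}$ and $\lambda^\ell\sim1/\epsilon$. So in both cases
$$\varphi(-\ell)\le C\epsilon,\qquad\varphi(\ell)\to0,\qquad\max_{|x|\le\ell}\varphi(x)\max(1,q^x)\le C.\tag{4.5}$$

The next two propositions are proved in Appendix A and Section 7 respectively.

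**Proposition 4.2.** *Let $x=o(N)$. If $T_N\to T\in(0,\infty)$, then $Y^*(x)\Rightarrow e^{T/12}\mathcal Z(2T,0)$. If $T_N\to\infty$, then $T_N^{-1/3}\log Y^*(x)\Rightarrow F_{\rm GUE}$.*

**Proposition 4.3.** *Suppose that $T_N\to T\in[0,\infty)$ and $\tau=\tau_N+z/(\chi\epsilon)$. Put $X_N=Z(0)$ and $\zeta=\nabla h^\xi_t$. Then, uniformly in $\xi$, we have $\mathbb EX_N^2\le C$ and*
$$\max_{|x|\le2\ell}\mathbb E|Z(x)-X_N|^2\to0,\tag{A}$$
$$\sup_{J,g}\ \mathbb E\Big|X_N\,\epsilon\sum_{x\in J}g(x)(\zeta(x)-\rho)\Big|\to0.\tag{B}$$
*The supremum is over intervals $J\subset[-2\ell,2\ell]$ of at most $1/\epsilon$ sites and deterministic functions with $|g|\le1$. If $T=0$, then $X^*_N\to e^{-z}$ in $L^2$.*

## 5. Likelihood ratios and proof of Theorem 1.2 (i), (ii)

**Proposition 5.1.** *In the setting of Proposition 4.3, take initial conditions along which $X_N\Rightarrow X$. Then $\|\mathbb E\Phi(h^\xi_t,\cdot)-\mu\|\to\mathsf d(X)$.*

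*Proof.* **Step 1: truncation.** Fix $A\ge1$ and put $x_\pm=\pm(\ell+\lfloor A/\epsilon\rfloor)$. Take $x_1=-\ell+\lfloor A/\epsilon\rfloor$ if $\rho<\frac12$, and $x_1=x_+$ if $\rho=\frac12$. Let $w$ be the weight of Lemma 3.2 for $h^\xi_t$, and let $f$ be the average of $L_w$ over $h^\xi_t$. We have $u_t=\varphi Z$ and $\mathbb EZ(x)^2\le C$. So Lemma 3.2 and (4.3)–(4.5) give
$$\limsup_N\|\mathbb E\Phi(h^\xi_t,\cdot)-f\mu\|\le Ce^{-cA}.\tag{5.1}$$
In the remaining steps, sums over $x$ run over $(x_-,x_1]$ and constants may depend on $A$.

**Step 2: simplifying the weight.** Put $\tilde w(x)=X_N\zeta(x)\varphi(x)$ on $(x_-,x_1]$. Since $\varphi(x_+)\to0$, the quantities $u_t(x_+)$, $\max w$ and $\max\tilde w$ tend to zero in probability. Together with (A) and $\sum\omega\le C$, this gives
$$\sum_xq^x(w(x)-\tilde w(x))^2\to0\quad\text{in probability}.$$
Let $H$ have law $\mu$ and be independent of $h^\xi_t$. Put $b=w(D-1)$ and $\tilde b=\tilde w(D-1)$. By Lemma 2.1(a),(b), both $\sum(b-\tilde b)$ and $\sum(b-\tilde b)^2$ tend to zero in probability, and $\sum\tilde b^2$ is tight.

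With high probability $b,\tilde b\ge-\frac12$ everywhere. On that range the derivative of $\log(1+b)-b$ is at most $2|b|$ in absolute value. The Cauchy–Schwarz inequality now gives $\log L_w-\log L_{\tilde w}\to0$ in probability.

**Step 3: replicas.** Take independent copies of $h^\xi_t$, indexed by $i\ge1$, and put $L^i=L_{w^i}(H)$ with the same $H$. In Steps 4 and 5 we show that $(L^i)_{i\ge1}$ converges in finite dimensional distributions to a sequence $(L^i_\infty)$. The limits have mean one and are i.i.d. conditionally on a $\sigma$-field $\mathcal G$. We claim that this implies
$$\mathbb E_\mu|f-1|\to\mathbb E\big|\mathbb E[L^1_\infty\mid\mathcal G]-1\big|.\tag{5.2}$$
Indeed, $L^1\ge0$ and its limit both have mean one, so $L^1$ is uniformly integrable. Given $H$, the $L^i$ are i.i.d. with mean $f(H)$. Truncating at level $K$ gives
$$\mathbb E\Big|\frac1j\sum_{i\le j}L^i-f(H)\Big|\le\frac K{\sqrt j}+2\,\mathbb E(L^1-K)_+,$$
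and the same bound holds for the limits. Let $N$, then $j$, then $K$ tend to infinity to obtain (5.2).

To find the joint limit we need the overlaps of the replicas. For a nonempty finite set $I$ and deterministic $g$ with $|g|\le C\omega$,
$$\Big(\prod_{i\in I}X^i_N\Big)\sum_xg(x)\Big(\prod_{i\in I}\zeta^i(x)-\rho^{|I|}\Big)\to0\quad\text{in }L^1.\tag{5.3}$$
To see this, replace the $\zeta^i$ by $\rho$ one at a time, conditioning on the other replicas. Split the sum into intervals $J$ of length between $1/(3\epsilon)$ and $1/\epsilon$, and apply (B) on each. The errors add up to $o(1)$, because $\sum_J\epsilon^{-1}\max_J\omega\le C$ by (4.3).

By Skorokhod's theorem we may assume that $X^i_N\to X^i$ almost surely, and that (5.3) holds almost surely for any given countable family of sequences $g$. We now argue conditionally on the replicas.

**Step 4: the case $\rho<\frac12$.** Put $y=\epsilon(x+\ell)\in[-A,A]$. By (4.3) and (4.4), $\varphi(x)\sim\beta\epsilon e^{\rho y}$ and $\omega(x)\asymp\epsilon$.

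By Lemma 2.1(c), we may assume that the $\eta(x)$, $x\le x_1$, are independent with means $(1+o(1))\epsilon e^y$. In particular $H(x_1)$ is tight. So $D(x)=(1+o_P(1))\epsilon^{-1}e^{-y}$ at every particle in $(x_-,x_1]$. Such a particle contributes the factor $1+\beta X_N^i\zeta^i(x)e^{-(1-\rho)y}+o_P(1)$ to $L_{\tilde w^i}$. The holes together contribute $\exp(-\sum\tilde w^i+o_P(1))$.

Replicas with $X^i=0$ give the limit $1$. For the others, apply (5.3) with $g(x)$ equal to $\epsilon$ times a continuous function of $y$. It shows that the particles, marked by $(\zeta^i(x))_i$, converge to a Poisson process $\mathcal P$ of intensity $e^ydy$ on $[-A,A]$ with independent ${\rm Ber}(\rho)$ marks $B^i_y$. Hence
$$L^i_\infty=\exp\Big(-\beta\rho X^i\int_{-A}^Ae^{\rho y}dy\Big)\prod_{y\in\mathcal P}\big(1+\beta X^iB^i_ye^{-(1-\rho)y}\big).$$
Take $\mathcal G=\sigma(\mathcal P)$. Averaging over the marks replaces $B_y^i$ by $\rho$. Thus $\mathbb E[L_\infty^1\mid\mathcal G]$ is the density of the Cox process of Section 1.3 with respect to the Poisson process, both restricted to $[-A,A]$. The distance between these restrictions increases to $\mathsf d(X)$ as $A\to\infty$. With (5.1) and (5.2), this proves the claim.

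**Step 5: the case $\rho=\frac12$.** The variables $\tilde b^i(x)$ are martingale differences in $x$. They have the predictable bound $X^i_N\varphi(x)\lambda^{G(x-1)}$. Since $H$ is nondecreasing and $G$ is nonincreasing,
$$\lambda^{G(x)}\le\lambda^{H(0)}\max(1,q^x),\qquad\text{and}\quad\mathbb E\lambda^{H(0)}=2.$$
By (4.4), the maximum of the predictable bounds tends to zero in probability.

The predictable covariation of the sums $\sum\tilde b^i$ and $\sum\tilde b^j$ is
$$X^i_NX^j_N\sum_x\zeta^i(x)\zeta^j(x)\varphi(x)^2\big(\lambda^{G(x-1)}-1\big).$$
By Lemma 2.1(b), the last factor has mean $q^{x-1}$ and variance $(\lambda-1)q^{x-1}$. Replacing it by its mean changes the sum, in $L^1$, by at most
$$C\sum_x\omega(x)(\epsilon\lambda^x)^{1/2}\le C\epsilon^{-1}\max_x\omega(x)\to0.$$
Here $\sum\omega\to1$. So by (5.3) the covariation converges to $\frac14X^iX^j(1+\mathbf 1_{\{i=j\}})$.

The conditional Lindeberg condition holds and the predictable covariations converge. The martingale central limit theorem [HH80, Corollary 3.1 and Theorem 2.23] then gives joint Gaussian limits for the sums $\sum\tilde b^i$. It also gives $\sum(\tilde b^i)^2\to\frac12(X^i)^2$. Expanding the logarithm in (3.6), we obtain
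$$L^i_\infty=\exp\Big(\tfrac12X^i(\mathcal N+\mathcal N^i)-\tfrac14(X^i)^2\Big),$$
where $\mathcal N,\mathcal N^1,\mathcal N^2,\dots$ are independent standard Gaussians. With $\mathcal G=\sigma(\mathcal N)$,
$$\mathbb E[L^1_\infty\mid\mathcal G]=\mathbb E\big[e^{X\mathcal N/2-X^2/8}\,\big|\,\mathcal N\big].$$
This is the density of $\mathcal N+X/2$ with respect to $\mathcal N$. Let $A\to\infty$ in (5.1) to conclude. ∎

**Lemma 5.2.** *If $X'$ is stochastically dominated by $X$, then $\mathsf d(X')\le\mathsf d(X)$.*

*Proof.* The density found in Step 4 increases when points are added to $\mathcal P$. The one found in Step 5 increases with $\mathcal N$. So the distance for $X'$ is attained on an increasing event. The probability of such an event does not decrease when the amplitude is increased. For $\rho<\frac12$, apply this on $[-A,A]$ and let $A\to\infty$. ∎

*Proof of Theorem 1.2 (i), (ii).* By (1.1), $V(\tau)\sim e^{-z}\sqrt{4\pi T_N}$. Propositions 4.2 and 4.3 give $X_N^*\Rightarrow e^{-z}W_T$. By Propositions 4.1 and 5.1, the distance from the packed initial condition converges to $\mathsf d(e^{-z}W_T)$.

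For any other sequence of initial conditions we have $X_N\le X^*_N$. Every subsequence therefore has a further subsequence on which $X_N$ converges in law to some $X'$ dominated by $e^{-z}W_T$. Along it the distance converges to $\mathsf d(X')$, which is at most $\mathsf d(e^{-z}W_T)$ by Lemma 5.2. ∎

## 6. Proof of Theorem 1.2 (iii)

In this section $T_N\to\infty$ and $\tau=\tau_N+z(\tau_0/\chi)^{1/3}$. We replace (A) by a comparison with stationary processes, in the spirit of [CP15].

**Lemma 6.1.** *We have $\max_{|x|\le\ell}|\log Z^*(x)-\log Z^*(0)|=o_P(T_N^{1/3})$.*

*Proof.* Put $r=(\tau-a)/(2\tau)$ and $M=\lfloor\sqrt N\rfloor$. For large $N$ we have $\ell\le N^{1/3}\log N<M$. Also $n(\tau,x)=n(\tau,0)-rx+O(1)$ for $|x|\le2M$. By Proposition 4.2, the configuration $\zeta=\nabla h^*_t$ has $rM+O_P(N^{1/3})$ particles in each of $(M,2M]$ and $(-2M,-M]$.

Let $\zeta^\pm$ be stationary ASEPs with Bernoulli densities $r\pm N^{-1/12}$, in the basic coupling with $\zeta$. For either sign, at time zero all sites with $\zeta>\zeta^\pm$ lie to the left of all sites with $\zeta<\zeta^\pm$. This persists, because opposite discrepancies annihilate instead of crossing [Lig76].

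Since $MN^{-1/12}\gg N^{1/3}$, with high probability $\zeta$ has more particles than $\zeta^-$ in $(M,2M]$, and fewer than $\zeta^+$ in $(-2M,-M]$. On that event $\zeta^-\le\zeta\le\zeta^+$ throughout $(-M,M]$. Hence
$$\max_{|x|\le\ell}|h^*_t(x)-h^*_t(0)-rx|\le\ell N^{-1/12}+O_P(\sqrt\ell)=o_P(N^{1/3}).$$
Multiply by $\epsilon$ and use $T_N^{1/3}\asymp\epsilon N^{1/3}$. ∎

*Proof of Theorem 1.2 (iii).* By (1.1), $\log V(\tau)=-(z+o(1))T_N^{1/3}$. Fix $\delta>0$ and put $K_N=\exp(\delta T_N^{1/3})\to\infty$. Proposition 4.2 and Lemma 6.1 give
$$\mathbb P\Big(\max_{|x|\le\ell}Z^*\le K_N^{-1}\Big)\to F_{\rm GUE}(z-\delta),\qquad\mathbb P\Big(\min_{|x|\le\ell}Z^*\ge K_N\Big)\to1-F_{\rm GUE}(z+\delta).\tag{6.1}$$

For the upper bound, apply Lemma 3.2 with $x_-=x_1=-\ell$ and $x_+=\ell+\lfloor A/\epsilon\rfloor$, so that $w=0$. We have $u(x)\le e^Au(\ell)$ on $[\ell,x_+]$. By (4.3) and (4.5), on the first event in (6.1),
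$$\|\Phi(h^\xi_t,\cdot)-\mu\|\le C(A)K_N^{-1}+2e^{-A}\qquad\text{for every }\xi.$$
By Proposition 4.1, letting $A\to\infty$, we get $\limsup d_N(t)\le1-F_{\rm GUE}(z-\delta)$.

For the lower bound, put $v(x)=q^x\varphi(x)$ and consider the statistic
$$S(H)=\sum_{|x|\le\ell}v(x)\big(\lambda^{H(x)}-1-\lambda^x\big).$$
Under $\Phi(h^*_t,\cdot)$ its mean is $\bar S=\sum vu=\sum\omega Z^*\ge\min Z^*$. By (4.3), with sums restricted to $[-\ell,\ell]$,
$$\epsilon\sum_{x\le y}v(x)\lambda^x\le C\varphi(y),\qquad\epsilon\sum_{y\ge x}v(y)\le Cv(x).$$
So (3.5) and (4.5) give
$$\operatorname{Var}S\le C\sum v\varphi(1+u)+C\sum v^2u\le C(1+\bar S).$$
The same computation with $u=0$ shows that under $\mu$ the statistic has mean zero and bounded variance.

By Chebyshev's inequality, $\{S>K_N/2\}$ has vanishing probability under $\mu$. On the second event in (6.1), it has probability at least $1-C/K_N$ under $\Phi(h^*_t,\cdot)$. Thus $\liminf d_N(t)\ge1-F_{\rm GUE}(z+\delta)$. Let $\delta\to0$. ∎

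## 7. Proof of Proposition 4.3 via self-averaging

### 7.1. Two-particle estimates

Here we assume only Condition 1.1, $\tau/\tau_0\to1$ and $\sup_NT_N<\infty$. Then $\epsilon^2\sqrt t\asymp\sqrt{T_N}$ is bounded and $\epsilon\sqrt t\to\infty$.

Fix a base point $x_0=o(N)$ and put $r=(\tau-a-x_0)/(2\tau)$, so that $r\to\rho$. For $0\le s\le t$ define
$$U_s(x)=\epsilon\chi\sqrt{4\pi t}\;e^{\gamma_rs}\,\lambda^{h^\xi_s(x)-k-r(x+a)}.$$
By (3.3) and the identity $r(1-r)\tau-r(x+a)=n(\tau,x)-(x-x_0)^2/(4\tau)$,
$$U_t(x)=(1+o(1))\sqrt{4\pi T_N}\,e^{-T_N/12}\,q^{(x-x_0)^2/(4\tau)}\,Y(x).\tag{7.1}$$
The $o(1)$ is deterministic and does not depend on $x$ or $\xi$. Put
$$\kappa(\xi)=\epsilon\chi\sum_y\lambda^{h^\xi_0(y)-k-\rho(y+a)}.$$
Summing two geometric series gives $\kappa(\xi)\le\kappa(*)\to1$.

**Lemma 7.1.** *The following hold uniformly in $\xi$.*

*(a) $\mathbb EU_t(x_0)=\kappa(\xi)+o(1)$.*

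*(b) $\mathbb EU_t(x)^2\le C$ and $\operatorname{Var}U_t(x)\le C\sqrt{T_N}$ for all $x$.*

*(c) For every finitely supported $g$,*
$$\mathbb E\Big|\sum_xg(x)\nabla U_t(x)\Big|^2\le C\big(\epsilon^2\|g\|_2^2+t^{-1}\|g\|_1^2\big).$$

*Proof.* Let $p_s(x,y)$ be the transition kernel of $\mathbf P^r$. The generator computation of Section 3.1 gives
$$U_s(x)=p_sU_0(x)+\int_0^s\sum_yp_{s-s'}(x,y)\,dM_{s'}(y).\tag{7.2}$$
The martingales $M(y)$ are orthogonal, since no two jump together. A jump multiplies $U(y)$ by $q$ or $\lambda$, so $d\langle M(y)\rangle_s\le C\epsilon^2U_s(y)^2ds$. Since $h^\xi_s\le h_0^*$, all sums converge, and
$$U_0(y)\le C\epsilon\sqrt t\,e^{-c\epsilon|y+a|},\qquad\|U_0\|_1\le C\sqrt t.\tag{7.3}$$
The Fourier transform of $p_s$ has modulus $\exp(-s(q^r+q^{1-r})(1-\cos\vartheta))$. Fourier inversion and Plancherel's identity give
$$p_s\le Cs^{-1/2},\qquad|\nabla p_s|\le Cs^{-1},\qquad\int_0^\infty\|g_s\|_2^2\,ds\le C\|g\|_2^2,\tag{7.4}$$
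where $g_s(y)=\sum_xg(x)\nabla_xp_s(x,y)$.

(a) By (3.3), the walk started from $x_0$ has at time $t$ mean $-a+O(\epsilon^2\tau)=-a+o(\sqrt t)$ and variance $(2+o(1))t$. By the local central limit theorem, $\sqrt{4\pi t}\,p_t(x_0,y)\to1$ uniformly on $|y+a|\le K/\epsilon$, for each fixed $K$. On this range, replacing $r$ by $\rho$ changes $U_0$ by a factor $1+o(1)$. The other values of $y$ contribute at most $Ce^{-cK}$ by (7.3).

(b) Let $F_s(x)=\mathbb EU_s(x)^2$. By (7.2),
$$F_s(x)\le(p_sU_0(x))^2+C\epsilon^2\int_0^s\sum_yp_{s-s'}(x,y)^2F_{s'}(y)\,ds'.\tag{7.5}$$
Summing over $x$ gives
$$\|F_s\|_1\le Cts^{-1/2}+C\epsilon^2\int_0^s(s-s')^{-1/2}\|F_{s'}\|_1\,ds'.$$
Iterating this inequality produces the series $\sum_j(C\epsilon^2\sqrt t)^j/\Gamma(\frac{j+1}2)$, which is bounded. Hence $\|F_s\|_1\le Cts^{-1/2}$.

Now split the integral in (7.5) at $s/2$. Use the $\ell^1$ bound on the first half to get
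$$\|F_s\|_\infty\le\frac{Ct}s+C\epsilon^2\int_{s/2}^s(s-s')^{-1/2}\|F_{s'}\|_\infty\,ds'.$$
The same iteration, applied to $s\|F_s\|_\infty$, gives $\|F_s\|_\infty\le Ct/s$. With these two bounds, the integral term in (7.5) at $s=t$ is at most $C\epsilon^2\sqrt t$. This term bounds the variance.

(c) Move the gradient onto the kernel in (7.2). The left side of (c) is then at most
$$\Big(\sum_yg_t(y)U_0(y)\Big)^2+C\epsilon^2\int_0^t\sum_yg_{t-s}(y)^2F_s(y)\,ds.$$
By (7.3) and (7.4), the first term is at most $C\|g\|_1^2/t$. The integral over $[0,t/2]$ contributes at most
$$C\epsilon^2t^{-2}\|g\|_1^2\int_0^t\|F_s\|_1\,ds\le C\|g\|_1^2/t.$$
On $[t/2,t]$ we have $F_s\le C$, so by (7.4) this part contributes at most $C\epsilon^2\|g\|_2^2$. ∎

### 7.2. Proof of Proposition 4.3

Since $V(\tau)\sim e^{-z}\sqrt{4\pi T_N}$, (7.1) reads
$$Z(x)=(1+o(1))\,e^{-z+T/12}\,\lambda^{(x-x_0)^2/(4\tau)}\,U_t(x).\tag{7.6}$$
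This holds for every sequence of base points with $|x_0|\le2\ell$, so all estimates are uniform in $x_0$. Taking $x_0=x$ gives $\mathbb EZ(x)^2\le C$.

Suppose that $T=0$. Lemma 7.1(a),(b) with $x_0=x$ gives $Z(x)=e^{-z}\kappa(\xi)+o(1)$ in $L^2$. This proves (A) and the last assertion of the proposition.

Suppose that $T>0$. Take $x_0=0$ and note that $\epsilon\ell^2/\tau\to0$. Lemma 7.1(c), with $g$ the indicator of an interval, gives
$$\mathbb E|U_t(x)-U_t(0)|^2\le C(\epsilon^2\ell+\ell^2/t)\to0\qquad\text{for }|x|\le2\ell.$$
This proves (A).

For (B), take $x_0\in J$. On $J$ the factor $\lambda^{(x-x_0)^2/(4\tau)}$ tends to one, and
$$\nabla U_t(x)=U_t(x)\big(1-q^{\zeta(x)-r}\big)=\epsilon U_t(x)\big(\zeta(x)-\rho+o(1)\big).$$
Lemma 7.1(c) bounds the second moment of $\sum_Jg\nabla U_t$ by $C(\epsilon+\epsilon^{-2}t^{-1})$, which tends to zero. By (7.6), $\epsilon\sum_Jg(x)Z(x)(\zeta(x)-\rho)\to0$ in $L^1$, uniformly in $J$ and $g$. Finally, (A) lets us replace $Z(x)$ by $X_N$. ∎

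## Appendix A. One point distribution

We prove Proposition 4.2 along the lines of Borodin and Olshanski [BO17]. They prove the Tracy–Widom limit for fixed $q$ and sketch the KPZ limit. At slope zero the KPZ limit is due to [ACQ11]. We use three published results.

**1. The Laguerre identity** [BO17]. Let $b=a+x\ge0$, and let $\mathfrak h=k-h^*_t(x)$ be the number of particles to the right of $x$. Put
$$\psi_j(y)=(-1)^j\sqrt{j!/(j+b)!}\;y^{b/2}e^{-y/2}L_j^b(y),$$
where $L^b_j$ is the Laguerre polynomial. Let $\mathcal X$ be the determinantal process on $\mathbb Z_{\ge0}$ with kernel $K(j,j')=\int_\tau^\infty\psi_j\psi_{j'}$. Then, for $v\ge0$,
$$\mathbb E\prod_{i\ge0}\frac1{1+vq^{\mathfrak h+i}}=\mathbb E\prod_{j\in\mathcal X}\frac1{1+vq^j}.\tag{A.1}$$
(The introduction of the arXiv version of [BO17] starts the left product at $i=1$. The case $t=0$ shows that it starts at $i=0$.) Note that $\mathcal X$ depends only on $\tau$ and $b$.

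**2. Edge asymptotics** [Joh01], [EK06, Section 3.2]. Put
$$\mathfrak m_j=\Big(\sqrt{j+\tfrac12}+\sqrt{j+b+\tfrac12}\Big)^2,\qquad\mathfrak s_j=\mathfrak m_j^{2/3}\big((j+\tfrac12)(j+b+\tfrac12)\big)^{-1/6}.$$
Suppose that $j\to\infty$ and that $b/j$ has a finite limit. Then $(\mathfrak m_j/\mathfrak s_j)^{1/2}\psi_j(\mathfrak m_j+\mathfrak s_jy)\to{\rm Ai}(y)$ locally uniformly. These functions are bounded by $C(y_0)e^{-y/4}$ on each half-line $y\ge y_0$.

**3. The KPZ–Airy identity** [ACQ11, BG16]. Let $(\mathfrak a_i)$ be the Airy point process, whose largest point has law $F_{\rm GUE}$. Then
$$\mathbb E\exp\big(-ve^{T/12}\mathcal Z(2T,0)\big)=\mathbb E\prod_i\big(1+ve^{T^{1/3}\mathfrak a_i}\big)^{-1}.\tag{A.2}$$

*Proof of Proposition 4.2.* By particle–hole reflection about $-a$, the law of $Y^*(x)$ is unchanged when $b$ is replaced by $-b$. So we may assume $b\ge0$. Write $n=n(\tau,x)$ and $\nu=T_N^{1/3}/\epsilon=\chi^{2/3}\tau_0^{1/3}$. Put $\mathcal A_N=\{(n-j)/\nu:j\in\mathcal X\}$.

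For $j=n-\nu y$ with $y$ bounded, we have $j\sim\rho^2\tau$ and $j+b\sim(1-\rho)^2\tau$. Using $(\sqrt n+\sqrt{n+b})^2=\tau$, we find
$$\mathfrak s_j\sim(\tau/\chi)^{1/3},\qquad\tau=\mathfrak m_j+\mathfrak s_j(y+o(1)),\qquad\nu\mathfrak s_j^2/\mathfrak m_j\to1.$$
By the edge asymptotics, $\nu K$ converges locally uniformly to the Airy kernel. So $\mathcal A_N$ converges in law, in the vague topology, to the Airy point process.

We claim that for every fixed $\theta>0$,
$$\limsup_N\ \mathbb E\sum_{y\in\mathcal A_N}e^{\theta y}<\infty.\tag{A.3}$$
Differentiating (A.1) at $v=0$ gives $\mathbb E\sum_{j\in\mathcal X}q^{j-n}=\frac\epsilon{1-q}\mathbb EY^*(x)$. Apply this to the ASEP with bias $\theta/\nu$ and the same $\tau$ and $b$. For that process $T_N=\theta^3$, so (7.1) and Lemma 7.1(a) with $x_0=x$ give (A.3).

The functions $y\mapsto\prod_{i\ge0}(1+\epsilon yq^i)^{-1}$ are decreasing and converge pointwise to $e^{-y}$. Hence they converge uniformly on $[0,\infty)$. Replacing $v$ by $vq^{-n}$ in (A.1), we get, uniformly in $v\ge0$,
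$$\mathbb Ee^{-vY^*(x)}=\mathbb E\prod_{y\in\mathcal A_N}\big(1+ve^{T_N^{1/3}y}\big)^{-1}+o(1).\tag{A.4}$$

Suppose that $T_N\to T\in(0,\infty)$. By (A.3), the points outside a large compact set have a uniformly small effect on the right side of (A.4). So it converges to the right side of (A.2), which proves the first claim.

Suppose that $T_N\to\infty$, and take $v=e^{-zT_N^{1/3}}$. If $\max\mathcal A_N>z+\delta$, the product in (A.4) tends to zero. If $\max\mathcal A_N<z-\delta$, minus its logarithm is at most
$$e^{-(T_N^{1/3}-1)\delta}\sum_{y\in\mathcal A_N}e^{y-z},$$
which tends to zero in probability by (A.3). Also, (A.3) and vague convergence give $\max\mathcal A_N\Rightarrow F_{\rm GUE}$. Hence
$$\mathbb E\exp\big(-e^{-zT_N^{1/3}}Y^*(x)\big)\to F_{\rm GUE}(z)\qquad\text{for every }z.$$
The function $y\mapsto\exp(-e^{T_N^{1/3}(y-z)})$ converges to $\mathbf 1_{\{y<z\}}$ uniformly away from $z$, and $F_{\rm GUE}$ is continuous. This proves the second claim. ∎
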